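\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\title{Osculating spaces and weak defectivity of Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the span of general osculating spaces of order at most $s$ to the Grassmannian $\G(r,n)$ in its Pl\"ucker embedding. We prove that it has the expected dimension, for any number of points, whenever $r+1\geq 100s$. For each $s$ the same holds for all but finitely many Grassmannians with $r\geq 2s$, and the bound $2s$ is optimal. We also prove that, with finitely many exceptions, Grassmannians with $r\geq4$ are not weakly defective, and hence are identifiable, in every subgeneric rank.
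\end{abstract}

\section{Overview}

Let $\G(r,n)\subset\P^{N-1}$, $N=\binom{n+1}{r+1}$, be the complex Grassmannian of $r$-planes in $\P^n$, with $n\geq 2r+1$. The cone $T^j_p$ over its $j$-th osculating space at a point $p$ has dimension
$$\rho_j=\sum_{l=0}^j\binom{r+1}{l}\binom{n-r}{l}.$$
By Terracini's lemma, $\G(r,n)$ is \emph{$h$-defective} exactly when $h$ general spaces $T^1_p$ span less than $\min\{h\rho_1,N\}$ dimensions. Baur, Draisma and de Graaf predicted when this happens.

\begin{Conjecture}[\cite{BDdG07}]
For $r\geq2$ the Grassmannian $\G(r,n)$ is $h$-defective only for $(r,n,h)\in\{(2,6,3),(3,7,3),(3,7,4),(2,8,4)\}$.
\end{Conjecture}

Bounds linear in $n$ were found in \cite{CGG05} and \cite{AOP12}, and the cases $h\leq12$ were settled in \cite{Bo13}. Using projections from spans of osculating spaces, Massarenti and Rischter proved non-defectivity for $h$ up to about $(\frac{n+1}{r+1})^{\lfloor\log_2r\rfloor}$, see \cite{MR19} and \cite[Theorem 3.5.1]{Ri17}. The strongest general bound we know of is due to Taveira Blomenhofer and Casarotti.

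\begin{Theorem}[\cite{BC23}]\label{thmBC}
If $h\leq N/\rho_1-\rho_1$ or $h\geq N/\rho_1+\rho_1$, then $\G(r,n)$ is not $h$-defective.
\end{Theorem}

Their argument also applies to osculating spaces of order $s$, and leaves a window of about $\rho_s$ values of $h$ undecided. Our main result removes the window for osculating spaces of arbitrary, and possibly different, orders.

\begin{Theorem}\label{main}
For each $r$ there is an integer $n_0(r)$ with the following property. Let $s\geq1$, and assume that either
\begin{itemize}
\item[(a)] $r+1\geq100s$, or
\item[(b)] $r\geq2s$ and $n\geq n_0(r)$.
\end{itemize}
Then for any $h$, any $0\leq s_1,\dots,s_h\leq s$ and general points $p_1,\dots,p_h\in\G(r,n)$,
$$\dim\big(T^{s_1}_{p_1}+\dots+T^{s_h}_{p_h}\big)=\min\{\rho_{s_1}+\dots+\rho_{s_h},\,N\}.$$
\end{Theorem}

Thus for fixed $s$ only finitely many Grassmannians with $r\geq2s$ are exceptional. If $s\leq r<2s$, the conclusion fails for all large $n$, see Section \ref{comparison}. The case $s=1$ gives the conjecture above for $r\geq99$, and for all but finitely many $(r,n)$.

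For secant varieties we prove more than non-defectivity. Let $h\rho_1<N$. The Grassmannian is \emph{not $h$-weakly defective} if a general hyperplane section singular at $h$ general points has isolated singularities there. It is \emph{$h$-identifiable} if a general point of the $h$-secant variety lies in the span of a unique set of $h$ points of $\G(r,n)$.

\begin{Theorem}\label{weak}
Assume that $r\geq199$, or that $r\geq4$ and $n$ is sufficiently large with respect to $r$. Then for every $h$ with $h\rho_1<N$ the Grassmannian $\G(r,n)$ is not $h$-weakly defective, and it is $h$-identifiable.
\end{Theorem}

Let us outline the method. We degenerate the problem to two problems, living on the two halves of the set of Pl\"ucker coordinates. Most osculating spaces go entirely to one half. A few are split, and leave only a small \emph{tail} on the opposite half. Each half then receives tails of decreasing dimensions, ending with dimension one, and each size fills the window left by the previous one.

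The stationarity argument of Lemma \ref{stat} is due to \AA dlandsvik \cite{Ad88}, Nenashev \cite{Ne17}, and Taveira Blomenhofer and Casarotti \cite{BC23}. We adapt it to reducible modules and to several families of subspaces. Dividing coordinates by weights follows Draisma \cite{Dr08}, and our tails are modelled on the slices in the differential Horace method of Alexander and Hirschowitz \cite{AH00}. That method was combined with the bound of \cite{BC23} for Segre--Veronese varieties in \cite{ABGO24}.

Section \ref{translates} treats general translates of subspaces. In Sections \ref{osculating} and \ref{degenerating} we decompose and degenerate osculating spaces. Theorems \ref{main} and \ref{weak} are proved in Sections \ref{nondef} and \ref{weaksec}. Section \ref{comparison} compares them with earlier results and lists what remains open.

\section{Spans of general translates}\label{translates}

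Let $G$ be a connected algebraic group and $W$ a finite dimensional $G$-module. Fix at most $q$ subspaces $U_i\subset W$ of dimension at most $\rho$, called \emph{types}. A \emph{configuration} $\ba=(a_i)$ consists of $a_i$ general translates of each $U_i$, called its \emph{pieces}. We write $\Sigma(\ba)$ for their sum and $\vol(\ba)=\sum a_i\dim U_i$ for its \emph{volume}. Adding $u$ to every non-zero entry of $\ba$ gives a configuration $\ba^{+u}$.

The \emph{core} $C(\ba)$ is the set of vectors that belong to $\Sigma(\ba)$ for a general choice of the translates. It is a submodule, it is contained in the general $\Sigma(\ba)$, and it grows with $\ba$. For a submodule $W'$ we set $\rk_{W'}U=\dim(U+W')/W'$. Two subspaces \emph{meet} if their intersection is non-zero.

\begin{Lemma}\label{stat}
If $U\subset W$ has dimension at most $u$, then $U\cap\Sigma(\ba)\subset C(\ba^{+u})$.
\end{Lemma}
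\begin{proof}
The numbers $\dim U\cap\Sigma(\ba^{+v})$ are non-decreasing in $v$ and lie in $[0,u]$. Hence for some $v\leq u$ the configurations $\bb=\ba^{+v}$ and $\bb^{+1}$ give the same number. Take two general realizations of $\bb$ differing in one piece. Their union is a general configuration between $\bb$ and $\bb^{+1}$, so the two sums and the sum of the union cut the same subspace on $U$. Replacing the pieces one at a time, we see that $U\cap\Sigma(\bb)$ does not depend on the general realization. So it lies in $C(\bb)\subset C(\ba^{+u})$.
\end{proof}

\begin{Definition}
A configuration $\bb$ is \emph{stable} if for every proper submodule $W'$ that meets some type we have
\begin{equation}\label{stable}
\sum_i\max\{b_i-\rho,0\}\,\rk_{W'}U_i>\dim W/W'.
\end{equation}
\end{Definition}

\begin{Lemma}\label{core}
Let $\bb$ be stable and $\ba\geq\bb$. If $C(\ba)$ meets some type, then $\Sigma(\ba)=W$.
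\end{Lemma}
\begin{proof}
Put $W'=C(\ba)$. In $W/W'$ the core of $\ba$ is zero. Take $\max\{b_i-\rho,0\}$ pieces of each type. By Lemma \ref{stat} applied in $W/W'$, none of their images meets the sum of the others. So the images are independent, and (\ref{stable}) fails. Therefore $W'=W$.
\end{proof}

\begin{Proposition}\label{fill}
Divide the pieces of $\ba$ into stages $0,1,\dots,f$, the pieces of stage $i$ having dimension at most $u_i$, with $u_0=\rho$ and $u_f=1$. Assume that stage $0$ is stable, that $\vol(\ba)<\dim W+\rho$, and that stage $i+1$ has volume at least $2q\rho u_i$ for all $i<f$. Then $\dim\Sigma(\ba)=\min\{\vol(\ba),\dim W\}$.
\end{Proposition}
\begin{proof}
Suppose there is a linear relation among the pieces of stages less than $f$. Let $i$ be the largest stage involved, and let $\bb$ consist of the stages $0,\dots,i$. Some piece of stage $i$ meets the sum of the other pieces of $\bb$, so by Lemma \ref{stat} its type meets $C(\bb^{+u_i})$. Lemma \ref{core} gives $\Sigma(\bb^{+u_i})=W$. This is impossible, because
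$$\vol(\bb^{+u_i})<\dim W+\rho-2q\rho u_i+q\rho u_i\leq\dim W.$$
Now add the lines of stage $f$ one at a time. If a general translate of such a line lies in the sum of the previous pieces, then the line lies in their core, and by Lemma \ref{core} that sum is already $W$.
\end{proof}

\section{Osculating spaces}\label{osculating}

Set $k=r+1$, $m=n+1$, $V=\C^m$ and $M=\bigwedge^kV$, and assume $k\geq2s+1$. For a $k$-dimensional subspace $E\subset V$ we have
$$T^j_E=\textstyle\bigwedge^{k-j}E\wedge\bigwedge^jV$$
by \cite[Proposition 3.2.1]{Ri17}. Divide the indices of the basis $e_1,\dots,e_m$ into sets $I^-$ and $I^+$ with $\lceil m/2\rceil$ and $\lfloor m/2\rfloor$ elements. Choose possibly empty subsets $J^\pm\subset I^\pm$ of \emph{marked} indices, leaving at least $k$ unmarked indices on each side. For a set of indices $S$ put
$$\ell(S)=|S\cap I^+|,\qquad\delta(S)=|S\cap J^-|-|S\cap J^+|.$$
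The \emph{layer} $\ell$ of $M$ is the span of the basis vectors $e_S$ with $\ell(S)=\ell$. Let $c=\lfloor(k-1)/2\rfloor$, so that $s\leq c\leq k-s-1$. Then $M=M^-\oplus M^+$, where $M^-$ is the sum of the layers $\ell\leq c$ and $M^+$ is the sum of the others.

Let $G$ be the product of the general linear groups of the four classes $J^\pm$, $I^\pm\setminus J^\pm$. A \emph{block} is the span of the $e_S$ with a prescribed number of indices in each class. The blocks are pairwise non-isomorphic irreducible $G$-modules, so every submodule of $M$ is a sum of blocks.

Choose $k$ unmarked indices on each side. Identify the span of these $2k$ basis vectors with $E_0\otimes\C^2$, where $\C^2=\langle f_-,f_+\rangle$ and $E_0\otimes f_\pm$ comes from $I^\pm$. From now on $E=E_0\otimes(f_-+f_+)$.

\begin{Lemma}\label{strings}
Let $j\leq s$. There are independent subspaces $R\subset M$, called \emph{strings}, such that $T^j_E=\bigoplus_R(T^j_E\cap R)$. Each string has a set $Y$ of indices other than the chosen $2k$, an integer $p\geq0$, and an \emph{order} $o=j-|Y|-p\geq0$, with the following properties.
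\begin{enumerate}
\item $R$ has a basis with one vector in each layer of $[\ell(Y)+p,\ \ell(Y)+k-|Y|-p]$. This interval contains $[s,k-s]$ and $[c-o,c+1+o]$. Each basis vector lies in a block, and its marked indices are those of $Y$.
\item $T^j_E\cap R$ projects isomorphically onto the span of any $o+1$ of these basis vectors.
\item For each $Y$ with $|Y|\leq j$ there are at most $4^k$ strings, and exactly $\binom k{|Y|}$ of them have $p=0$.
\item For $\tau\geq0$ we have $\sum_R\max\{o+1-\tau,0\}=\rho_{j-\tau}$, where $\rho_i=0$ for $i<0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Write $M=\bigoplus_Y\bigwedge^{k-|Y|}(E_0\otimes\C^2)\wedge e_Y$. Decompose each term into irreducible $GL_2$-modules $R=\det^p\otimes\Sym^d\C^2$, with $d=k-|Y|-2p$. Those with $p=0$ have multiplicity $\dim\bigwedge^{k-|Y|}E_0$. The strings are the summands with $o=j-|Y|-p\geq0$, which gives (3).

The monomials $f_-^{d-x}f_+^x$ form the basis in (1). Its layers include $[j-o,k-j+o]$, and this contains both stated intervals.

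In the term indexed by $Y$, the space $T^j_E$ is spanned by the products with at most $j-|Y|$ factors from $E_0\otimes f_+$ and all other factors from $E$. This is a sum of weight spaces for the torus of $GL_2$ that is diagonal in the basis $f_-+f_+,\ f_+$. So it is the direct sum of its intersections with the summands. The intersection is zero if $o<0$, and otherwise
$$T^j_E\cap R={\det}^p\otimes(f_-+f_+)^{d-o}\Sym^o\C^2.$$
By a Vandermonde determinant, a non-zero polynomial with a non-zero root of multiplicity $d-o$ has at least $d-o+1$ terms. This proves (2). Replacing $j$ by $j-\tau$ lowers every order by $\tau$, which proves (4).
\end{proof}

\section{Degenerating osculating spaces}\label{degenerating}

Fix a small rational $\lambda>0$ and put $w(S)=\ell(S)-c-\frac12+\lambda\delta(S)$. This is negative on $M^-$ and positive on $M^+$. For rational $\mu\in[0,1]$ define
$$D_\mu(t)\,e_S=t^{\max\{w(S),0\}-\mu w(S)}e_S,$$
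replacing $t$ by a power to clear denominators. A \emph{limit of order $j$} is a subspace $\lim_{t\to0}D_\mu(t)T^j_F$, for some $\mu$ and some $k$-dimensional $F\subset V$.

\begin{Lemma}\label{semi}
Let $L_i$ be limits of orders $s_i$, and let $g_i\in G$. Then $\dim\sum g_iL_i\leq\dim\sum T^{s_i}_{p_i}$ for general points $p_i$.
\end{Lemma}
\begin{proof}
Up to a constant, $w(S)$ is additive in the elements of $S$. Hence, up to a scalar, $D_\mu(t)$ is $D_0(t)$ composed with a diagonal element of $GL(V)$. Moreover $D_\mu(t)$ commutes with $G$. So $g_iL_i=\lim D_0(t)T^{s_i}_{F_i(t)}$ for suitable $F_i(t)$. The map $D_0(t)$ is invertible for $t\neq0$, and we conclude by semicontinuity.
\end{proof}

We use two kinds of limits.

\smallskip
\emph{Whole limits.} Fix a general $F$. By Lemma \ref{strings} and semicontinuity, $T^j_F$ projects injectively to each of $M^-$ and $M^+$. The images $P_j^-$ and $P^+_j$ are the limits for $\mu=0$ and $\mu=1$. There are finitely many submodules, so modulo each of them $P_j^\pm$ has rank at least that obtained from any special choice of $F$.

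\smallskip
\emph{Split limits.} These come from the special subspace $E$. We order pairs of integers lexicographically.

\begin{Lemma}\label{split}
Let $1\leq j\leq s$, $0\leq o_0\leq j$ and $|\delta_0|\leq s$. There is a limit $A\oplus A'$ of order $j$, with \emph{body} $A\subset M^+$ and \emph{tail} $A'\subset M^-$, such that:
\begin{enumerate}
\item it is spanned by $o+1$ basis vectors of each string, all in the layers $[c-o,c+1+o]$;
\item a string contributes to $A'$ if and only if $(o,\delta(Y))\geq(o_0,\delta_0)$;
\item $\dim A'=1$ if $(o_0,\delta_0)=(j,0)$.
\end{enumerate}
The same holds with $M^+$ and $M^-$ exchanged and $\delta$ replaced by $-\delta$.
\end{Lemma}
\begin{proof}
Let $0<\mu<1$ and $\nu=\mu/(1-\mu)$. Up to the factor $1-\mu$, the exponent of $t$ is $w$ on $M^+$ and $\nu|w|$ on $M^-$. For all but finitely many $\nu$ the exponents along each string are distinct. By Lemma \ref{strings}(2), the limit of $T^j_E\cap R$ is then spanned by the $o+1$ basis vectors of smallest exponent. The exponents increase as we move away from $c+\frac12$ in either direction, so (1) holds.

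One of these vectors lies in $M^-$ exactly when layer $c$ has smaller exponent than layer $c+1+o$, that is, when
$$\nu<\theta(o,\delta):=\frac{2o+1+2\lambda\delta}{1-2\lambda\delta},\qquad\delta=\delta(Y).$$
For small $\lambda$ the function $\theta$ is strictly increasing on the pairs with $0\leq o\leq s$ and $|\delta|\leq s$. Taking $\nu$ slightly below $\theta(o_0,\delta_0)$ gives (2).

There is just one string of order $j$. For $\nu$ slightly below $2j+1$, its layer $c-1$ has exponent $3\nu/2>j+\frac12$, so this string contributes only its vector in layer $c$. This gives (3). The last assertion is symmetric.
\end{proof}

\section{Non-defectivity of Grassmannians}\label{nondef}

In this section we prove Theorem \ref{main}. Put $\rho=\rho_s$ and $q=5s+1$. After adding points of order zero or discarding points, we may assume
$$N\leq\sum\rho_{s_i}<N+\rho,$$
and we must show that the osculating spaces span $M$.

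If at least $2q\rho^2$ points have order zero, we take them as the last stage and apply Proposition \ref{fill} to the irreducible $GL(V)$-module $M$, for which stability is automatic. So assume there are fewer. In both cases of the theorem $2q\rho^2\leq N/2$, by the estimates below. Hence the points of some order $j\geq1$ contribute at least $N/2s$ to $\sum\rho_{s_i}$.

\subsection{Distributing the points}\label{distribute}

In each case we will choose $f\leq2s$ split limits of order $j$ with tails in $M^-$, of dimensions $u_1,\dots,u_f$, the last being the one of Lemma \ref{split}(3). With $u_0=\rho$, we assign the $i$-th of them to $\lceil2q\rho u_{i-1}/u_i\rceil$ points of order $j$. We do the same with tails in $M^+$. We also reserve $\rho$ further points of order $j$. Let $\Omega$ be $\rho_j$ times the number of all these points. We will check that
\begin{equation}\label{omega}
\Omega\leq N/2s\qquad\text{and}\qquad\Omega<\dim M^\pm.
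\end{equation}

Give every point that is not split its whole limit in $M^+$. Then move the unreserved ones to $M^-$, one at a time, until the volume in $M^-$ exceeds $\dim M^--\rho$. By (\ref{omega}) this does happen, and the volume is then at most $\dim M^-$. Finally give some reserved points the split limit with one-dimensional tail in $M^-$. Each of them moves one unit of volume from $M^+$ to $M^-$, so we can reach
$$\text{volume in }M^-=\dim M^-,\qquad\dim M^+\leq\text{volume in }M^+<\dim M^++\rho.$$

Translate the limit of each point by its own general element of $G$. In $W=M^\pm$ we obtain a configuration with at most $q$ types: the spaces $P_0^\pm,\dots,P_s^\pm$, the bodies, and the tails. Let stage $0$ consist of the whole limits and the bodies, and stage $i\geq1$ of the tails of the $i$-th kind.

If stage $0$ is stable in both halves, Proposition \ref{fill} shows that each half is spanned. These are two non-empty open conditions on the translates, so they hold together, and Lemma \ref{semi} proves the theorem. It remains to choose the split limits and to check (\ref{omega}) and stability.

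\subsection{The case $k\geq100s$}

Take $J^\pm=\varnothing$ and $f=1$, so the blocks are the layers. Set $x=k/s\geq100$ and $y=m/k\geq2$. Let $b_\ell=\binom{|I^-|}{k-\ell}\binom{|I^+|}{\ell}$ be the dimension of layer $\ell$, and $\beta=\max b_\ell$. We have
$$x^{2s}\leq\rho\leq(9x^2y)^s,\qquad k+1\leq(2x)^s,\qquad\beta\geq\frac N{k+1}\geq\Big(\frac{y^x}{2x}\Big)^s\geq\rho^5.$$
Comparing consecutive terms in the sum defining $\rho_i$ gives $\rho_{i-1}\leq\rho_i/20$ for $i\leq s$.

The ratio
$$\frac{b_{\ell+1}}{b_\ell}=\frac{k-\ell}{\ell+1}\cdot\frac{|I^+|-\ell}{|I^-|-k+\ell+1}$$
is at least $1$ for $\ell<c$, at most $1$ for $\ell>c$, and lies in $[\frac12,2]$ for $|\ell-c|\leq s$. Number the layers of $W=M^\pm$ starting from the one next to $c+\frac12$. It follows that
\begin{equation}\label{central}
\text{the $i$-th layer of $W$ has dimension at least }2^{-i}\beta,\qquad1\leq i\leq s+1.
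\end{equation}
In a layer of $W$ outside $[s,k-s]$, at least $k-s$ indices lie on one given side, and $|I^\pm|\leq0.51m$. So these layers have total dimension at most
\begin{equation}\label{extreme}
\binom ks\,0.51^{k-s}N\leq(12x^2\,0.51^x)^s\beta\leq2^{-k/2}\beta.
\end{equation}

Since $\Omega\leq5q\rho^3$, condition (\ref{omega}) holds. After we discard $\rho$ pieces of each type, the whole limits in $W$ still have volume at least
$$\dim W-\rho^4\geq(1-2/\rho)\dim W.$$
We verify (\ref{stable}) using only these pieces. Let $W'$ be a proper submodule meeting some type, and let $\tau$ be the number of layers of $W$ in $[s,k-s]$ that are not in $W'$. By Lemma \ref{strings},
$$\rk_{W'}P_i^\pm\geq\rho_i-\rho_{i-\tau}\geq(1-20^{-\tau})\rho_i.$$

\emph{Suppose $\tau>s$.} Then every $P^\pm_i$ injects into $W/W'$, so $W'$ meets a body or a tail. By Lemma \ref{split}(1) it contains one of the first $s+1$ layers. Hence $\dim W'\geq2^{-s-1}\beta>\rho^4$, and (\ref{stable}) follows.

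\emph{Suppose $1\leq\tau\leq s$.} By (\ref{extreme}) we have $\dim W/W'\leq(\tau+1)\beta$. One of the first $\tau+1$ layers lies in $W'$, so $\dim W'\geq2^{-\tau-1}\beta$ by (\ref{central}). Therefore $\dim W/W'\leq(1-9^{-\tau})\dim W$. Since $20^{-\tau}+2/\rho<9^{-\tau}$, we get (\ref{stable}).

\emph{Suppose $\tau=0$.} Then $\dim W/W'\leq2^{-k/2}\beta$. We claim that $\rk_{W'}P_i^\pm\geq2^{-k/4}\rho_i$. The string with $Y=\varnothing$ and $p=0$ has all layers, so the rank is at least $1$. This suffices if $m\leq5k$, because then $\rho\leq(45x^2)^s\leq2^{k/4}$. If $m>5k$, use the strings of $T^i_E$ with $p=0$, $|Y|=i$ and $Y\subset I^\pm$. They contain every layer of $W$ outside $[s,k-s]$, and their number is
$$\binom ki\binom{|I^\pm|-k}{i}\geq4^{-i}\binom ki\binom{m-k}i\geq\tfrac12\,4^{-i}\rho_i\geq2^{-k/4}\rho_i.$$
This proves the claim. The left side of (\ref{stable}) is therefore at least $2^{-k/4}\beta/4>2^{-k/2}\beta$. This completes case (a).

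\subsection{The case of fixed $k$}\label{fixedk}

Now let $m\to\infty$. All implied constants depend only on $k$. Put $\varepsilon=m^{-1/(2k)}$ and $|J^\pm|=\lfloor\varepsilon m\rfloor$. Then $\rho_i\asymp m^i$ and $\dim M^\pm\asymp N\asymp m^k$, and a block with $i$ marked indices has dimension $\asymp\varepsilon^iN$.

By Lemma \ref{strings}(3), the space $T^j_E$ has $\asymp m^{j-o}$ strings of order $o$. Among them, $O(\varepsilon^im^{j-o})$ have at least $i$ marked indices. For $o<j$, the number with $\delta(Y)\geq1$ is $\asymp\varepsilon m^{j-o}$, and likewise for $-\delta(Y)\geq1$. Apply Lemma \ref{split} with the $f=2j$ thresholds
$$(0,1),\ (1,-s),\ (1,1),\ (2,-s),\ \dots,\ (j-1,1),\ (j,0).$$
The tails have dimensions of order
$$\varepsilon m^j,\ m^{j-1},\ \varepsilon m^{j-1},\ m^{j-2},\ \dots,\ \varepsilon m,\ 1.$$
Consecutive ratios are $O(\varepsilon m)$. This is the purpose of the marked indices: ratios of order $m$ would use too many points when $k=2s+1$. Since $k\geq2s+1$, we obtain
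\begin{equation}\label{sizes}
\Omega=O(m^{2s}/\varepsilon+\varepsilon m^{2s+1})=O(\varepsilon N),\qquad\text{volume of all tails}=O(\rho^2)=O(N/m).
\end{equation}
In particular (\ref{omega}) holds for large $m$.

We check stability for $W=M^+$, the other half being symmetric. Let $W'$ be any proper non-zero submodule. Let $\Lambda$ be the family of $k$-sets indexing the basis of $W$, and $\Lambda''$ the subfamily of those with $e_S\notin W'$. Put $\pi=|\Lambda''|/|\Lambda|$. Let $\pi_l$ be the proportion of all $l$-sets of indices that are contained in a member of $\Lambda''$. By double counting, $\pi_l\geq\pi_s$ for $l\leq s$.

\begin{Lemma}\label{shadow}
For $l\leq s$ we have $\rk_{W'}P^+_l\geq(\pi_l-O(1/m))\rho_l$.
\end{Lemma}
\begin{proof}
Choose $k$ indices in each of the four classes, identify the span of their basis vectors with $E_0\otimes\C^4$, and specialize $F$ to $E_0\otimes(1,1,1,1)$. Let $Y$ be an $l$-set that avoids these $4k$ indices and is contained in some $S\in\Lambda''$. The subspace $\bigwedge^{k-l}F\wedge e_Y\subset T^l_F$ projects injectively to the block of $S$. Indeed, the projection is a comultiplication $\bigwedge^{k-l}E_0\to\bigotimes_\alpha\bigwedge^{k_\alpha}E_0$, and its composite with multiplication is a non-zero scalar. Different sets $Y$ involve different basis vectors of $M$. So the rank is at least $\binom kl\big(\pi_l\binom ml-O(m^{l-1})\big)$.
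\end{proof}

Let $i\leq k$ be the least integer such that, among the blocks of $W$ with at most $i$ marked indices, some lie in $W'$ and some do not.

\begin{Lemma}\label{expansion}
There is $\kappa>0$, depending only on $k$, such that $\pi_s\geq\pi+\kappa\varepsilon^i-O(1/m)$.
\end{Lemma}
\begin{proof}
First, there are blocks $B'\subset W'$ and $B''\not\subset W'$ of $W$, each with at most $i$ marked indices, that differ by moving one index to another class. If $i=0$, take unmarked blocks in two consecutive layers. If $i>0$, take a block with $i$ marked indices that behaves differently from those with fewer, and unmark one index. Since $k-1\geq s$, every set indexing $B'$ has an $s$-subset contained in a member of $\Lambda''$.

Next we construct a random pair $Y\subset S$. Up to an error $O(1/m)$, the number $\xi=|S\cap I^-|$, for uniform $S\in\Lambda$, has law proportional to $\binom k\xi$ on $[0,k-c-1]$. Likewise $\eta=|Y\cap I^-|$, for a uniform $s$-set $Y$, has law proportional to $\binom s\eta$ on $[0,s]$. We have $k-c-1\geq s$, and $\binom kv/\binom sv$ is strictly increasing on $[0,s]$. So these two laws satisfy
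$$\Pr(\xi\geq v)>\Pr(\eta\geq v),\qquad1\leq v\leq s.$$
Hence they have a coupling supported on $\eta\leq\xi$ that gives positive mass to every such pair. To obtain it, put a small mass on each such pair and couple the remaining masses monotonically.

Given $(\xi,\eta)$, choose $S$ uniformly with $|S\cap I^-|=\xi$, and then an $s$-set $Y\subset S$ uniformly with $|Y\cap I^-|=\eta$. This is possible because $|S\cap I^+|\geq c+1>s$. The sets $S\in\Lambda$ and $Y$ are each uniform up to $O(1/m)$ in total variation. Given $S$, every $s$-subset of $S$ has probability at least some constant $\kappa'>0$. Therefore
$$\pi_s\geq\pi+\kappa'\dim B'/\dim W-O(1/m),$$
and $\dim B'/\dim W$ is at least a constant times $\varepsilon^i$.
\end{proof}

For a body $A$ we have
$$\rk_{W'}A\geq\pi\dim A-O(\varepsilon^i\rho_j).$$
This is trivial for $i=0$. If $i>0$ and the blocks with fewer than $i$ marked indices lie in $W'$, then $\pi=O(\varepsilon^i)$. If instead they lie outside $W'$, then $A\cap W'$ comes from strings with at least $i$ marked indices, and has dimension $O(\varepsilon^i\rho_j)$.

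By (\ref{sizes}), stage $0$ has volume at least $\dim W-O(N/m)$, and the whole limits have volume at least $\frac12\dim W$. Discarding $\rho$ pieces of each type costs $O(N/m)$. By Lemmas \ref{shadow} and \ref{expansion}, the left side of (\ref{stable}) is at least
$$\pi\dim W+\tfrac12\kappa\varepsilon^i\dim W-O(\varepsilon^{i+1}N+N/m).$$
Since $\varepsilon\to0$ and $\varepsilon^i\geq m^{-1/2}$, this exceeds $\pi\dim W=\dim W/W'$ for large $m$. This completes case (b) and the proof of Theorem \ref{main}.\qed

\begin{Corollary}\label{projections}
Under the hypotheses of Theorem \ref{main}, assume $\sum\rho_{s_i}<N$. Then the projection of $\G(r,n)$ from the span of $T^{s_1}_{p_1},\dots,T^{s_h}_{p_h}$ has image of dimension
$$\min\Big\{(r+1)(n-r),\ N-1-\sum\rho_{s_i}\Big\}.$$
\end{Corollary}
\begin{proof}
Apply the theorem with one more general point, of order one. This computes the rank of the differential of the projection at that point.
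\end{proof}

\section{Weak defectivity and identifiability}\label{weaksec}

We use two published results.
\begin{itemize}
\item[-] For $3\leq k\leq m-3$ the dual variety of the Grassmannian is a hypersurface \cite{KM87}. Equivalently, a general hyperplane section singular at a given point has an ordinary double point there.
\item[-] If $h\rho_1<N$ and the Grassmannian is not $h$-weakly defective, then a general hyperplane section singular at $h$ general points is smooth elsewhere \cite[Theorem 1.4]{CC02}.
\end{itemize}
The second result and Terracini's lemma give $h$-identifiability, since such a section would also be singular at the points of any other decomposition.

\begin{proof}[Proof of Theorem \ref{weak}]
By Theorem \ref{main}, $h$ general tangent spaces are independent. Hence the pairs formed by $h$ points with independent tangent spaces and a hyperplane tangent at all of them form an irreducible variety. Having an ordinary double point at the first point is an open condition on it. By symmetry among the points, it suffices to find one such pair. Forgetting points, we may assume that $h$ is maximal with $h\rho_1<N$.

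Add $N-1-h\rho_1$ points of order zero. Run the construction of Section \ref{distribute} with $s=2$ and $j=1$, with two changes:
\begin{itemize}
\item[-] we arrange volume $\dim M^--1$ in $M^-$, and hence $\dim M^+$ in $M^+$;
\item[-] we require the number $b$ of last-stage tails in $M^-$ to be at least $2q\rho\rho_1$.
\end{itemize}
The second requirement already holds in case (a). In case (b) it adds $O(m^3)$ to the volume of the tails and $O(m^4)$ to $\Omega$, so (\ref{sizes}) persists because $k\geq5$. The proofs of stability are unchanged. Note that $P_2^-$ is one of the types, although every piece now has dimension at most $\rho_1$. By Proposition \ref{fill}, the pieces span $M^+$ and a hyperplane of $M^-$.

Single out one whole piece of order one in $M^-$, which we may take to be $P_1^-$ itself. Let $\ba$ consist of all the other pieces in $M^-$, except the $b$ last-stage tails. Then $\ba^{+\rho}$ contains stage $0$, and
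$$\vol(\ba^{+\rho})<\dim M^--b+q\rho\rho_1<\dim M^-.$$
By Lemmas \ref{stat} and \ref{core} we get $P_2^-\cap\Sigma(\ba)=0$.

Let $\mathcal H$ be the space of linear forms on $M$ that vanish on $M^+$, $\Sigma(\ba)$ and $P_1^-$. It has dimension $b+1$, and it surjects onto
$$(P_2^-/P_1^-)^*\cong(T^2_F/T^1_F)^*.$$
So a general member of $\mathcal H$ cuts a section with an ordinary double point at $F$.

The translates of the last-stage tail map to an irreducible constructible subset of $\P(\mathcal H^*)=\P^b$. By the last step in the proof of Proposition \ref{fill}, this subset spans $\P^b$. A general hyperplane section of an irreducible non-degenerate variety spans that hyperplane. Hence $b$ general translates determine a general member $H_0$ of $\mathcal H$. So for general translates, the form $H_0$ vanishing on all the limits has an ordinary double point at $F$.

Finally, write the translated limits as $\lim D_0(t)T^{s_i}_{F_i(t)}$, as in Lemma \ref{semi}. The distinguished point is constantly $F$, since it has $\mu=0$. The limits are independent and span a hyperplane. So for small $t\neq0$ the spaces $D_0(t)T^{s_i}_{F_i(t)}$ are independent, and are annihilated by a form $H_t$ tending to $H_0$. The form $H_t\circ D_0(t)$ is tangent to the Grassmannian at the $h$ points of order one. It also tends to $H_0$, because $D_0(t)$ tends to the projection onto $M^-$. Thus for small $t\neq0$ it has an ordinary double point at $F$, and we have the required pair.
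\end{proof}

\section{Comparison with earlier results}\label{comparison}

\emph{The bound $r\geq2s$.} Suppose $s<k\leq2s$. For general $E$ and $E'$, the non-zero space $\bigwedge^{k-s}E\wedge\bigwedge^sE'$ lies in both $T^s_E$ and $T^s_{E'}$, while $2\rho_s\leq N$ for large $n$. So the bound in Theorem \ref{main}(b) cannot be lowered. An analogous threshold appears for generic forms of degree $d$ in many variables, where Fr\"oberg's conjecture is proved up to degree $2d-1$ in \cite{BDL26}. The theorem of \cite{AH00} on points of bounded multiplicity concerns high powers of a line bundle on a fixed variety, and does not apply to the Pl\"ucker embedding.

\smallskip
\emph{Osculating projections.} In \cite[Section 3.3]{Ri17}, projections from at most $\frac{n+1}{r+1}$ osculating spaces are shown to be birational, for orders up to $r-1$. Corollary \ref{projections} determines generic finiteness for any number of osculating spaces, for orders up to $r/2$ and $n$ large.

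\smallskip
\emph{Identifiability.} By \cite[Theorem 1.5]{MM24}, if $(h+1)\rho_1\leq N$ and $\G(r,n)$ is not $(h+1)$-defective, then it is $h$-identifiable. With Theorem \ref{thmBC} this gives identifiability for $h\leq N/\rho_1-\rho_1-1$. Even complete non-defectivity would in general miss the largest $h$ with $h\rho_1<N$, which Theorem \ref{weak} includes. That value can be exceptional: $\G(2,9)$ is not $5$-identifiable \cite{BV18}.

\smallskip
\emph{Open cases.} We have not proved the full conjecture of Baur, Draisma and de Graaf. Our results leave finitely many Grassmannians undecided, all with $2\leq r\leq98$, and we have not computed $n_0(r)$. For $r=2,3$ and $n$ large, Theorem \ref{main} and \cite{MM24} give identifiability for $h\leq\lfloor N/\rho_1\rfloor-1$, and we do not decide the value $h=\lfloor N/\rho_1\rfloor$.

\end{document}
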